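\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\operatorname{Prob}}

\newtheorem{theorem}{Theorem}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\newtheorem{proposition}{Proposition}
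\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{K\"ahler--Einstein metrics with\\ prescribed large cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct K\"ahler--Einstein metrics of positive curvature with prescribed cone angles larger than $2\pi$ along a prescribed divisor, in complex dimension greater than one and in the range where the Ding functional is unbounded below. For every effective ample divisor $D$ on a Calabi--Yau manifold of odd dimension, the equation $\Ric\omega=\omega-a[D]$ is solvable for all $a>0$ outside a set of density zero. After adding a fixed divisor, the same holds on every odd-dimensional projective manifold of positive geometric genus. For smooth $D$ it also holds on very general hypersurfaces of degree at least $n+2$, in every dimension $n\ge2$. This extends to higher dimensions, for most angles, the existence theorem of Bartolucci, De Marchis and Malchiodi for spherical conical metrics in positive genus.
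\end{abstract}

\section{Introduction}

Conical metrics of constant positive curvature behave very differently on the two sides of the angle $2\pi$. For smaller angles they minimize a geodesically convex functional, and their theory has been carried from Riemann surfaces to K\"ahler--Einstein metrics in all dimensions. For larger angles the convexity is lost, the functional soon becomes unbounded below, and most of what is known concerns Riemann surfaces. In this paper we prove an existence theorem for large angles in higher dimensions.

Let $X$ be a connected complex projective manifold of dimension $n$, and let $A=\sum_j(\beta_j-1)A_j$ be an effective $\RR$-divisor, with $A_j$ locally given by $z_j=0$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\Ric\omega=-dd^c\log\omega^n$.

\begin{definition}\label{d:ke}
A \emph{conical K\"ahler--Einstein metric representing $A$} is a closed positive $(1,1)$-current $\omega$ with continuous local potentials, which is a smooth K\"ahler metric with $\Ric\omega=\omega$ on $X\setminus\supp A$, and whose volume form is locally $\prod_j|z_j|^{2(\beta_j-1)}$ times a continuous positive volume form.
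\end{definition}

Thus $\Ric\omega=\omega-[A]$ as currents, and $2\pi\beta_j$ is called the cone angle along $A_j$. For $n=1$, the form $2\pi\omega$ is the area form of a spherical conical metric. In that case Bartolucci, De Marchis and Malchiodi \cite{BDM} proved that on a surface of \emph{positive genus} every effective divisor with non-critical angles and positive Gauss--Bonnet area is represented. On the sphere this is false.

Our main result shows that in odd dimensions the geometric genus plays the same role. A set $\mathcal E\subset(0,\infty)$ has \emph{density zero} if the outer measure of $\mathcal E\cap(0,R)$ is $o(R)$, and similarly for sets of integers. Numerical equivalence is denoted by $\equiv$.

\begin{theoremIntro}\label{t:A}
Let $X$ have odd dimension $n\ge3$, and suppose $H^0(X,K_X)\ne0$. Let $D$ and $\Delta$ be effective $\RR$-divisors such that $D$ is numerically equivalent to an ample line bundle and $K_X\equiv\Delta+\kappa D$ for some $\kappa\ge0$. Then for all $a>0$ outside a set of density zero, there is a conical K\"ahler--Einstein metric representing $\Delta+aD$.
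\end{theoremIntro}

One can take $\Delta=0$ if $K_X$ is trivial, or if $K_X$ is ample and $D$ is proportional to it. For any $X$ as in the theorem one can take $\Delta\in|K_X|$. No smoothness, genericity or symmetry is required of $X$'s divisors. For example, on any Calabi--Yau threefold and along any smooth ample surface in it, most cone angles are realized. In even dimensions we obtain the following, which includes very general quartic K3 surfaces.

\begin{theoremIntro}\label{t:B}
Let $X\subset\PP^{n+1}$, $n\ge2$, be a very general hypersurface of degree at least $n+2$, and let $D$ be any smooth hypersurface section of $X$. Then for all $a>0$ outside a set of density zero, there is a conical K\"ahler--Einstein metric representing $aD$.
\end{theoremIntro}

For the one-dimensional problem we refer to \cite{Tro,LT,BDM,CL15,MP}. Xu and Zhu \cite{XZ} showed that for large angles the bound $\lambda_1\ge2$ of Lichnerowicz survives for the holomorphic extension of the Laplacian, and they pointed out the analogy with K\"ahler geometry. That analogy is our starting point. Their bound is a case of H\"ormander's estimate, whose integrated form is Berndtsson's convexity theorem \cite{Bn}. We apply this convexity to spaces of holomorphic sections, where it remains available although the Ding functional is not convex.

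In higher dimensions, angles smaller than $2\pi$ are treated in \cite{Be,JMR,GP,BBEGZ}, among many other works. The variational results of \cite{Be,Zh} apply as long as the Ding functional is coercive. Examples with large angles also come from branched covers and from toric geometry \cite{BB13}. Saddle point solutions of a different Monge--Amp\`ere problem, on domains, were studied recently in \cite{CLMZ}. Apart from constructions by symmetry or by coverings, we have found no existence theorem in the literature for a prescribed divisor when $n\ge2$ and the Ding functional is unbounded below. This is the range treated here.

We follow the min-max scheme of \cite{BC,DM,BDM}. On a Riemann surface, low energy forces the area to concentrate at a bounded number of points, by the inequality of Chen and Li \cite{CL91}. In higher dimensions the volume can also concentrate along subvarieties, and arbitrarily many points are possible if they are in special position. Our substitute is the following inequality (see Theorem~\ref{t:MT}). Here $L$ is ample, $\omega_0\in c_1(L)$ is a K\"ahler form, and $E$ is the Monge--Amp\`ere energy.

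\begin{theoremIntro}\label{t:C}
Let $n\ge2$ and $0<\eta<1$. For all $k$ outside a set of density zero there is a proper Zariski closed set $T\subset X^k$ with the following property. Suppose that $x_0,\dots,x_k$ are distinct, $(x_1,\dots,x_k)\notin T$, and
\[
k\le\frac{t^nL^n}{(n+1)^n}<k+1-16n^2\eta .
\]
Then there are neighborhoods $B_i$ of $x_i$ and a constant $C$ such that every continuous $\omega_0$-psh function $\varphi$ satisfies
$\min_i\int_{B_i}e^{-t(\varphi-E(\varphi))}\omega_0^n\le C$.
\end{theoremIntro}

The number $(n+1)^n$ is the anticanonical volume of $\PP^n$, as in Fujita's bound \cite{Fu}, and $k$ counts bubbles. It is essential that $x_0$ is arbitrary and may depend on the other points. Theorem~\ref{t:C} controls only the configurations outside $T$. This is enough in Theorem~\ref{t:A}, because a product of holomorphic $n$-forms defines a cohomology class on $X^k$ that vanishes on every proper subvariety.

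We point out two limitations. We obtain most angles, not all of them. Also, the metrics are conical in the sense of Definition~\ref{d:ke}; we do not claim that they are quasi-isometric to a model cone.

In Section~\ref{s:ding} we reduce existence to a topological statement about the Ding functional. Section~\ref{s:sesh} contains an estimate for Seshadri constants, from which Theorem~\ref{t:C} is derived in Section~\ref{s:MT}. Theorems~\ref{t:A} and~\ref{t:B} are proved in Section~\ref{s:top}, and Section~\ref{s:disc} lists open problems.

\section{The Ding functional}\label{s:ding}

From now on $n\ge2$, and $D,\Delta$ are effective $\RR$-divisors with $D\equiv L$ ample and $K_X\equiv\Delta+\kappa D$, $\kappa\ge0$. Put $V=L^n$ and $dV=\omega_0^n/V$. Let $\calP$ be the convex set of continuous $\omega_0$-psh functions, with the uniform topology. For $\varphi\in\calP$ put $\omega_\varphi=\omega_0+dd^c\varphi$ and
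\[
\MA(\varphi)=\frac{\omega_\varphi^n}{V},\qquad
E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\omega_0^{n-j}.
\]
We use the following standard facts, for which \cite{GZ} is a general reference.
\begin{enumerate}
\item[(a)] $E$ is increasing and concave, $E(\varphi+c)=E(\varphi)+c$ for constants $c$, and $E(\psi)-E(\varphi)\le\int(\psi-\varphi)\MA(\varphi)$.
\item[(b)] The $\omega_0$-psh functions with $\sup\varphi=0$ form a compact subset of $L^1$, on which $\int e^{-s\varphi}dV$ is bounded for small $s>0$. For every $s>0$ this integral is bounded on each subset where $E$ is bounded.
\item[(c)] For a probability density $f\in L^2$, the equation $\MA(\varphi)=f\,dV$ has a unique solution in $\calP$ with $\sup\varphi=0$. The map $f\mapsto\varphi$ is continuous, and it sends bounded subsets of $L^2$ to relatively compact subsets of $\calP$ \cite{Ko03,Ko08}.
\item[(d)] For continuous $\chi$, the largest $\omega_0$-psh function $P(\chi)\le\chi$ is continuous, and $\MA(P(\chi))$ is carried by $\{P(\chi)=\chi\}$. The operator $P$ is $1$-Lipschitz for the uniform norm.
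\item[(e)] If $\psi$ is psh and $s'>s>0$ are such that $e^{-s'\psi}$ is integrable near $x$, then $x$ has a neighborhood $B$ such that $\int_Be^{-s\psi'}dV$ is bounded for psh $\psi'$ close to $\psi$ in $L^1$ \cite{DK}. By Skoda's theorem this applies if $s\,\nu(\psi,x)<1$, where the Lelong number is normalized by $\nu(\log|z|^2,0)=1$.
\end{enumerate}

By the $\partial\bar\partial$-lemma there are continuous functions $g,f_0\ge0$, smooth and positive on $U=X\setminus\supp(D+\Delta)$, such that
\[
dd^c\log g=[D]-\omega_0,\qquad dd^c\log f_0=[\Delta]+\kappa[D]+\Ric\omega_0,\qquad \int f_0\,dV=1 .
\]
For $t>0$ put $f_t=g^tf_0$, and consider the equation
\begin{equation}\label{e:MA}
\MA(\varphi)=\mu_\varphi:=\frac{f_te^{-t\varphi}dV}{\int f_te^{-t\varphi}dV},\qquad\varphi\in\calP .
\end{equation}
A solution satisfies $\Ric\omega_\varphi=t\omega_\varphi-[\Delta]-(t+\kappa)[D]$. It is smooth and K\"ahler on $U$, by the Laplacian estimate of \cite[Appendix B]{BBEGZ} and the Evans--Krylov theory, as in \cite[Lemma 3.6]{BBEGZ}. Hence $t\omega_\varphi$ is a conical K\"ahler--Einstein metric representing $\Delta+aD$ with $a=t+\kappa$.

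The Ding functional of \eqref{e:MA} is
\[
\calD_t(\varphi)=-E(\varphi)-\log\|ge^{-\varphi}\|_{L^t(f_0dV)} .
\]
It is continuous in $(t,\varphi)$, nonincreasing in $t$, and unchanged when a constant is added to $\varphi$. Note that
\begin{equation}\label{e:mu}
\mu_\varphi=e^{t\calD_t(\varphi)}f_t\,e^{-t(\varphi-E(\varphi))}dV .
\end{equation}

In place of a gradient flow we use the Ricci iteration, whose monotonicity is well known \cite{Ru}. For fixed $t$, let $R\varphi\in\calP$ be defined by $\MA(R\varphi)=\mu_\varphi$ and $\sup R\varphi=0$. By (c), $R$ is continuous.

\begin{lemma}\label{l:R}
We have $\calD_t\le\calD_t(\varphi)$ on the segment from $\varphi$ to $R\varphi$. If $\calD_t(R\varphi)=\calD_t(\varphi)$, then $\varphi$ solves \eqref{e:MA}.
\end{lemma}
\begin{proof}
Put $Q(\psi)=\int\psi\,d\mu_\varphi-E(\psi)$. Jensen's inequality gives
\[
\calD_t(\psi)-\calD_t(\varphi)\le Q(\psi)-Q(\varphi),
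\]
with equality only if $\psi-\varphi$ is constant. By (a), $Q$ is convex and is minimized at $R\varphi$. Both claims follow.
\end{proof}

The next proposition adapts Struwe's monotonicity argument \cite{St}.

\begin{proposition}\label{p:minmax}
Let $B$ be a nonempty compact metric space, $t_1>0$ and $\Lambda\in\RR$. Suppose that a continuous map $H_0:B\to\{\calD_{t_1}<-\Lambda\}\subset\calP$ is not null-homotopic in this sublevel set. Then \eqref{e:MA} is solvable for almost every $t$ in some interval $(t_1-\delta,t_1)$.
\end{proposition}
\begin{proof}
Let $\ell(t)=\inf_H\max\calD_t\circ H$, where $H$ runs over the continuous extensions of $H_0$ to maps from the cone over $B$ to $\calP$. The function $\ell$ is nonincreasing and $\ell(t_1)\ge-\Lambda$. So it is finite for $t\le t_1$, and $\ell(t)>\max\calD_t\circ H_0$ on an interval $(t_1-\delta,t_1)$. Fix a point $t$ of this interval at which $\ell$ is differentiable. Choose $s_j\uparrow t$ and extensions $H_j$ with $\max\calD_{s_j}\circ H_j\le\ell(t)+C(t-s_j)$.

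Attach to $R^2\circ H_j$ a collar made of the segments from $H_0$ to $RH_0$ and from $RH_0$ to $R^2H_0$. The result is an extension of $H_0$, and $\calD_t<\ell(t)$ on the collar by Lemma~\ref{l:R}. Hence some $\varphi_j$ in the image of $H_j$ satisfies
\begin{equation}\label{e:chain}
\ell(t)\le\calD_t(R^2\varphi_j)\le\calD_t(R\varphi_j)\le\calD_t(\varphi_j)\le\calD_{s_j}(\varphi_j)\le\ell(t)+C(t-s_j).
\end{equation}
Normalize $\sup\varphi_j=0$. The function $G_j(r)=\log\|ge^{-\varphi_j}\|_{L^{1/r}(f_0dV)}$ is convex by H\"older's inequality. By \eqref{e:chain}, its average slope on $[1/t,1/s_j]$ is bounded below. By (b), $G_j(r_0)$ is bounded above for a fixed large $r_0$. Convexity shows that $G_j(1/t)$ is bounded above, and then so is $-E(\varphi_j)=\calD_t(\varphi_j)+G_j(1/t)$.

By (b), the densities of $\mu_{\varphi_j}$ are now bounded in $L^2$. By (c), a subsequence of $R\varphi_j$ converges in $\calP$ to some $\psi$. From \eqref{e:chain} we get $\calD_t(R\psi)=\calD_t(\psi)$, so $\psi$ is a solution.
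\end{proof}

\section{A Seshadri constant at $k+1$ points}\label{s:sesh}

For distinct points $x_i\in X$, let $L(c_i)$ denote the class $\pi^*L-\sum c_iE_i$ on their blow-up. If $W\subset X$ is an irreducible subvariety of dimension $p\ge1$, its strict transform has degree $L^p\cdot W-\sum c_i^p\mult_{x_i}W$ in this class. We often use the following dimension count: if $\sum c_i^n<V$, then for large $m$ some nonzero section of $mL$ has multiplicity at least $mc_i$ at each $x_i$.

Fix a countable algebraically closed field $\kk\subset\CC$ over which $X$ and $L$ are defined. A point of $X^k$ is \emph{generic} if it lies on no proper subvariety defined over $\kk$. By Seshadri's criterion \cite{La} there is $\epsilon_0>0$ with $L\cdot C\ge\epsilon_0\mult_xC$ for all points $x$ and curves $C$.

\begin{theorem}\label{t:sesh}
Fix $0<\eta<1$. For all $k$ outside a set of density zero the following holds. If $(x_1,\dots,x_k)$ is generic and $x_0$ is any other point, then the class $L(c,\dots,c)$ on the blow-up of $x_0,\dots,x_k$ is nef for $c^n=V/(k+1+\eta)$.
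\end{theorem}

When all the points are very general, the optimal statement with $\eta=0$ is the subject of the recent preprints \cite{OA}. They do not cover a dependent point $x_0$, and we do not use them. Our proof combines an argument of K\"uchle \cite{Ku} with the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL}. The use of almost homogeneous multiplicities and integrality is modeled on the case of surfaces; see \cite{HR}.

\subsection{Generic points}

\begin{lemma}\label{l:kuchle}
Let $(x_1,\dots,x_k)$ be generic. If $0\le c_i\le\gamma\le\epsilon_0$ and $\sum c_i^n+(2\gamma)^n\le V$, then $L(c_i)$ is nef.
\end{lemma}
\begin{proof}
Let $C\subset X$ be an integral curve and $m_i=\mult_{x_i}C$. We must show $L\cdot C\ge\sum c_im_i$. This is clear if at most one $m_i$ is nonzero. Otherwise renumber so that $m_2\ge m_1>0$. For $\theta<1$ and $m$ large, there is a nonzero section of $mL$ with multiplicity at least $\theta m(c_2+\gamma)$ at $x_2$ and at least $\theta mc_i$ at $x_i$ for $i\ge3$. It can be chosen defined over $\kk(x_2,\dots,x_k)$. Then it does not vanish at $x_1$, so it does not vanish identically on $C$. Hence
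$L\cdot C\ge\theta(\sum_{i\ge2}c_im_i+\gamma m_2)\ge\theta\sum_ic_im_i$. Let $\theta\to1$.
\end{proof}

Define $b=b(k)$ by $b^n=V/(k+1+4^n)$. For large $k$, the lemma with $\gamma=2b$ shows that
\begin{equation}\label{e:nef}
L(b\theta_i^{1/n})\ \text{ is nef whenever }\ 0\le\theta_i\le2,\quad \textstyle\sum_{i=1}^k\theta_i\le k+1 .
\end{equation}
Given $\Lambda\ge1$, call $k$ \emph{$\Lambda$-special} if there are a generic $k$-tuple and an irreducible subvariety $W$ of dimension $1\le p\le n-1$ with
\[
L^p\cdot W\le b^p\Big(\Lambda+\sum_{i=1}^km_i\Big),\qquad m_i=\mult_{x_i}W .
\]

\begin{lemma}\label{l:special}
The $\Lambda$-special integers have density zero.
\end{lemma}
\begin{proof}
Let $k$ be large and $\Lambda$-special, and put $r=p/n$. By \eqref{e:nef},
\begin{equation}\label{e:weights}
\sum\theta_i^rm_i\le b^{-p}L^p\cdot W\le\Lambda+\sum m_i
\end{equation}
for all the weights allowed there. Taking one weight equal to $2$ and the others equal to $1$ gives $m_i\le M:=\Lambda/(2^{1/n}-1)$ for all $i$.

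Order the points so that $m_1\ge\dots\ge m_k$, and fix an integer $q>8n^2M\Lambda$. Suppose $m_q>m_{k+1-q}$. Put $\theta=1/(4nM)$, and use the weight $1+\theta$ at the first $q$ points, $1-\theta$ at the last $q$ points, and $1$ elsewhere. Since $(1\pm\theta)^r\ge1\pm r\theta-\theta^2$, we obtain
\[
\Lambda\ge q(r\theta-2\theta^2M)\ge q/(8n^2M),
\]
a contradiction. So all but at most $2q$ of the $m_i$ equal one integer $m\le M$.

Now \eqref{e:weights} shows that the positive integer $e=L^p\cdot W$ equals $b^p(mk+O(1))$, where the error depends only on $n$ and $\Lambda$. Hence $m\ge1$ and $e=mV^rk^{1-r}(1+O(1/k))$, that is,
\[
k=\big(e/(mV^r)\big)^{1/(1-r)}+O(1).
\]
There are boundedly many pairs $(m,p)$, and $k\le k_1$ forces $e=O(k_1^{1-1/n})$. So there are $O(k_1^{1-1/n})$ special integers up to $k_1$.
\end{proof}

\subsection{One dependent point}

\begin{lemma}\label{l:bezout}
Suppose that $L(c_i)$ is nef, $c_i\ge0$, and that all members of a linear system in $|mL|$ have multiplicity at least $mc_i$ at $x_i$. Let $W$ be an irreducible component of the base locus, of dimension $1\le p\le n-1$, along which all members have multiplicity at least $h$. Then
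\[
(h/m)^{n-p}\Big(L^p\cdot W-\sum c_i^p\mult_{x_i}W\Big)\le V-\sum c_i^n .
\]
\end{lemma}
\begin{proof}
Resolve the base ideal on a smooth model dominating the blow-up. Let $M$ be the free moving part and $N$ the pullback of $mL(c_i)$. Let $F$ be the part of the fixed divisor whose components map onto $W$. Then $N-M-F$ is effective, and $N$ and $M$ are nef. Therefore
\[
N^n\ge N^n-M^n=(N-M)\cdot\sum_{j=0}^{n-1}N^jM^{n-1-j}\ge F\cdot M^{n-1-p}\cdot N^p .
\]
The cycle $F\cdot M^{n-1-p}$ pushes forward to $e$ times the strict transform of $W$, where $e\ge h^{n-p}$ is the Samuel multiplicity of the base ideal along $W$. The inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sesh}]
Let $k$ be large, and suppose that an integral curve $C$, with multiplicities $m_i$ at $x_i$, satisfies $L\cdot C<c\sum_{i=0}^km_i$. Put $\delta=\eta/2^n$. We show that $k$ is $\Lambda$-special for $\Lambda=(3n/\delta)^n(4^n+2)$; then Lemma~\ref{l:special} finishes the proof.

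Since $c\le\epsilon_0$, the curve passes through at least two of the points. We may thus assume $x_1\in C$. Let $x_*$ be one of the $k+1$ points at which the multiplicity $m_*$ of $C$ is largest. As $(1+\delta)^n<1+\eta$, for large $m$ there is a nonzero section $\sigma$ of $mL$ with multiplicity at least $cm$ at every $x_i$ and at least $(1+\delta)cm$ at $x_*$.

Let $\kk_1\subset\CC$ be the algebraic closure of $\kk(x_2,\dots,x_k)$. The objects $x_0,x_1,C,\sigma$ are defined over a finitely generated extension of $\kk_1$. So they are the fibers, at a $\kk_1$-generic point $s_0$, of families over a smooth irreducible affine $\kk_1$-variety $S$. After shrinking $S$, the multiplicity conditions hold in every fiber. The points $x_2,\dots,x_k$ are constant in these families. The total space $\calC\subset X\times S$ of the curves dominates $X$, because $x_1$ is generic over $\kk_1$.

Regard $\sigma$ as a section on $X\times S$. Let $\calV_j$ be the space of its derivatives by differential operators on $S$ of order at most $j$. If an irreducible subvariety $\calW\subset X\times S$ dominates $X$, then
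\begin{equation}\label{e:diff}
\calV_j\text{ vanishes on }\calW\iff\mult_\calW\sigma>j .
\end{equation}
Indeed, at a general point of $\calW$ the tangent space of $S$ surjects onto the normal space of $\calW$; compare \cite[\S2]{EKL}. Differentiation along $S$ does not lower the multiplicities at $x_2,\dots,x_k$. An operator of order $j$ lowers those at $x_0$ and $x_1$ by at most $j$.

Take $j=\mult_\calC\sigma$. By \eqref{e:diff}, some element of $\calV_j$ restricts at $s_0$ to a section that does not vanish identically on $C$. Hence
\[
m\,L\cdot C\ge cm\sum_{i=0}^km_i+\delta cm\,m_*-j(m_0+m_1),
\]
and so $j>\delta cm/2$. Put $h=\lfloor\delta cm/(2n)\rfloor$. Then $\calV_{nh}$ vanishes on $\calC$. Choose a chain
\[
\calC\subset\calW_n\subset\calW_{n-1}\subset\dots\subset\calW_0,
\]
where $\calW_i$ is an irreducible component of the zero set of $\calV_{ih}$. Their relative dimensions over $S$ lie between $1$ and $n-1$, so $\calW_i=\calW_{i+1}$ for some $i$. By \eqref{e:diff}, $\sigma$ has multiplicity greater than $(i+1)h$ along $\calW_i$. Thus every element of $\calV_{ih}$ has multiplicity greater than $h$ along $\calW_i$.

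Restrict $\calV_{ih}$ to $s_0$, and let $W$ be a component of the fiber of $\calW_i$. Since $b\le c$, Lemma~\ref{l:bezout} applies to the points $x_1,\dots,x_k$ and the class $L(0,b,\dots,b)$. This class is nef by \eqref{e:nef} and has volume $(4^n+2)b^n$. For large $m$ we have $h/m\ge\delta b/(3n)$. We conclude that
$L^p\cdot W-b^p\sum_{i\ge2}\mult_{x_i}W\le\Lambda b^p$, as claimed.
\end{proof}

\section{An improved Moser--Trudinger inequality}\label{s:MT}

Fix $0<\eta<1$, and let $k\ge2$ be an integer for which Theorem~\ref{t:sesh} holds with $\eta/2$ in place of $\eta$. Choose a rational number $c>0$ with
\[
k+1+\eta/2<V/c^n<k+1+\eta .
\]
Let $\Sigma\subset X^{k+1}$ consist of the tuples with a repeated point, together with the tuples of distinct points for which $L(c,\dots,c)$ is not ample. This set is symmetric, and it is Zariski closed because ampleness is open in families.

Let $T\subset X^k$ be the Zariski closure of the set of $(x_1,\dots,x_k)$ which have a repeated point or extend to a tuple of distinct points in $\Sigma$. The latter set is constructible. It contains no generic point, since in that case $L(c,\dots,c)$ is a convex combination of the nef class of Theorem~\ref{t:sesh} and an ample class $L(\epsilon,\dots,\epsilon)$. Hence $T$ is a symmetric \emph{proper} subset of $X^k$. We put
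\[
u(t)=Vt^n/(n+1)^n .
\]
The following statement contains Theorem~\ref{t:C}.

\begin{theorem}\label{t:MT}
Suppose that $k\le u(t)<k+1-16n^2\eta$ and $(x_0,\dots,x_k)\notin\Sigma$. Then there are neighborhoods $B_i$ of $x_i$ and a constant $C$ such that
\[
\min_i\int_{B_i}e^{-t(\varphi-E(\varphi))}dV\le C\qquad\text{for all }\varphi\in\calP .
\]
\end{theorem}

\subsection{Jets and holomorphic sections}

The first lemma uses a generalized Wronskian, as in value distribution theory. Put $N_s=\binom{n+s}{n}$ and
\[
M_s=\sum_{|\alpha|\le s}\alpha_1=\frac{sN_s}{n+1},
\]
where $\alpha$ runs over multi-indices of length $n$.

\begin{lemma}\label{l:wronski}
Let $\sigma_1,\dots,\sigma_{N_s}$ be holomorphic germs at $0\in\CC^n$ whose $s$-jets are linearly independent. Then $|\sigma_1\cdots\sigma_{N_s}|^{-2\gamma}$ is integrable near $0$ for $0<\gamma<1/M_s$.
\end{lemma}
\begin{proof}
The determinant $\mathrm{Wr}(\sigma)=\det(\partial^\alpha\sigma_j)_{|\alpha|\le s}$ has no zeros near $0$. Let $\pi$ be a log resolution of $\prod\sigma_j$, and let $F=\{w_1=0\}$ be a prime divisor on it, in local coordinates $w$. The action of $\pi$ on $s$-jets is block triangular, with the symmetric powers of $d\pi$ on the diagonal. Hence
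$\mathrm{Wr}(\sigma\circ\pi)=(\mathrm{Wr}(\sigma)\circ\pi)\,J^{M_s}$, where $J=\det d\pi$. Each term of $\mathrm{Wr}(\sigma\circ\pi)$ contains exactly $M_s$ derivatives in $w_1$. Therefore
\[
\sum_j\ord_F(\sigma_j\circ\pi)\le M_s(1+\ord_FJ).
\]
This gives integrability by the change of variables formula.
\end{proof}

Fix a Hermitian metric on $L$ with curvature $\omega_0$. A section $\sigma$ of $K_X+mL$ then defines a measure, which we write as $|\sigma|^2dV$. Put $\|\sigma\|_\varphi^2=\int|\sigma|^2e^{-m\varphi}dV$ and $N=h^0(K_X+mL)$. For $\varphi\in\calP$ with $\sup\varphi=0$, choose a basis $\sigma_1,\dots,\sigma_N$ that is orthonormal for $\|\cdot\|_0$ and orthogonal for $\|\cdot\|_\varphi$. Write $\|\sigma_j\|_\varphi^2=e^{-w_j}$, so that $w_j\le0$. The next estimate is known; see \cite{BF,Zh}, and \cite{BB22} for the method.

\begin{lemma}\label{l:quant}
Given $\epsilon>0$, for all large $m$ and all such $\varphi$ we have
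$\sum_jw_j\ge(1+\epsilon)mN\,E(\varphi)$.
\end{lemma}
\begin{proof}
By uniform approximation we may assume that $\omega_\varphi$ is smooth and K\"ahler. Let $\varphi_r$, $0\le r\le1$, be the geodesic from $0$ to $\varphi$ \cite{Ch}. It is convex in $r$, so $\dot\varphi_0\le0$. The energy is affine along it, so $E(\varphi)=\int\dot\varphi_0\,dV$. By Berndtsson's theorem \cite{Bn}, minus the logarithm of the determinant of $\|\cdot\|^2_{\varphi_r}$, relative to $\|\cdot\|_0^2$, is convex in $r$. Its value at $r=1$ is therefore at least its derivative at $r=0$:
\[
\sum_jw_j\ge m\int\dot\varphi_0\sum_j|\sigma_j|^2dV .
\]
By the asymptotics of the Bergman kernel \cite{Ti}, $\sum_j|\sigma_j|^2\le(1+\epsilon)N$ for large $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:MT}}

We may assume $\sup\varphi=0$. Write $|E|=-E(\varphi)$ and $F_i(r)=\log\int_{B_i}e^{-r\varphi}dV$. The neighborhoods $B_i$ will be shrunk finitely many times. Constants $C$ do not depend on $\varphi$. Since $u(t)<V/c^n$, we have $t<(n+1)/c$.

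\medskip\noindent\textbf{Step 1: a larger exponent.}
Fix $t<\tau<(n+1)/c$ and $\epsilon>0$. We claim that
\begin{equation}\label{e:tau}
\sum_{i=0}^kF_i(\tau)\le(1+\epsilon)(k+1+\eta)\,\tau|E|+C .
\end{equation}
Take $m$ large and $s=\lfloor cm\rfloor$. The class $m\pi^*L-(s+n)\sum E_i$ is ample. By Kodaira vanishing, $H^0(K_X+mL)$ surjects onto the direct sum of the spaces of $s$-jets at $x_0,\dots,x_k$. Given a basis $(\sigma_j)$, take a nonzero maximal minor of the matrix of this map, and expand it along the $k+1$ blocks by Laplace's rule. We find \emph{disjoint} sets $I_0,\dots,I_k$, each of size $N_s$, such that the $\sigma_j$ with $j\in I_i$ have independent $s$-jets at $x_i$.

Put $\gamma=\tau/((m-\tau)N_s)$. Then $\gamma M_s<1$ for large $m$, because $\tau c<n+1$. The $\|\cdot\|_0$-orthonormal bases form a compact set. By Lemma~\ref{l:wronski} and (e), we can therefore choose the $B_i$ so that for each such basis, and suitable disjoint $I_i$,
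\[
\int_{B_i}\prod_{j\in I_i}|\sigma_j|^{-2\gamma}dV\le C\qquad(0\le i\le k).
\]
Apply this to the basis attached to $\varphi$, and put $G_i=\prod_{j\in I_i}(e^{w_j}|\sigma_j|^2)^{1/N_s}$. H\"older's inequality gives $\int G_ie^{-m\varphi}dV\le1$. A second application gives
\[
\int_{B_i}e^{-\tau\varphi}dV\le\Big(\int_{B_i}G_i^{-\tau/(m-\tau)}dV\Big)^{1-\tau/m}
\le C\exp\Big(-\frac{\tau}{mN_s}\sum_{j\in I_i}w_j\Big).
\]
The $I_i$ are disjoint and $w_j\le0$, so Lemma~\ref{l:quant} yields
\[
\sum_iF_i(\tau)\le(1+\epsilon)(N/N_s)\,\tau|E|+C .
\]
As $N/N_s\to V/c^n<k+1+\eta$, this proves \eqref{e:tau}.

\medskip\noindent\textbf{Step 2: a smaller exponent.}
Let $\psi$ be $\omega_0$-psh, with Lelong numbers $\nu_i$ at $x_i$. The class $L(\nu_i)$ is pseudoeffective. Intersecting it with $L(c,\dots,c)^{n-1}$ gives
\[
\sum\nu_i\le V/c^{n-1}\le\tfrac32(k+1)c .
\]
So $\nu_i\le3c$ for at least half of the indices. Put $\alpha=1/(4c)$; note that $\alpha<t$, since $u(t)\ge k$. By (b) and (e), we can shrink the $B_i$ so that for every $\varphi$, at least half of the indices satisfy $F_i(\alpha)\le C$.

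\medskip\noindent\textbf{Step 3: interpolation.}
Let $F=\min_iF_i(t)$. We must show $F\le t|E|+C$, so we may assume $F\ge0$. Each $F_i$ is convex and $F_i(0)\le0$. Thus $F_i(\tau)\ge(\tau/t)F$ for all $i$. For the indices of Step 2 we have the better bound
\[
F_i(\tau)\ge\frac{\tau-\alpha}{t-\alpha}F-C\ge\frac\tau t\Big(1+\frac{1-t/\tau}{4(n+1)}\Big)F-C,
\]
where we used $\alpha/t\ge\alpha/\tau>1/(4(n+1))$. Summing and comparing with \eqref{e:tau}, we get
\[
(k+1)\Big(1+\frac{1-t/\tau}{8(n+1)}\Big)F\le(1+\epsilon)(k+1+\eta)\,t|E|+C .
\]
Finally,
\[
1-\frac{tc}{n+1}\ge1-\Big(\frac{u(t)}{k+1}\Big)^{1/n}\ge\frac{k+1-u(t)}{n(k+1)}>\frac{8(n+1)\eta}{k+1}.
\]
So the coefficient of $F$ exceeds $(1+\epsilon)(k+1+\eta)$ if $\tau$ is chosen close to $(n+1)/c$ and $\epsilon$ is small. \qed

\section{From cycles to conical metrics}\label{s:top}

Let $\FF=\ZZ/2$, or let $\FF=\QQ$ if $n$ is odd. Call a class $\gamma\in H_n(X;\FF)$ \emph{$k$-essential} if its cross power $\gamma^{\times k}$ is not in the image of $H_{nk}(T';\FF)\to H_{nk}(X^k;\FF)$ for any proper Zariski closed subset $T'\subset X^k$. Recall that $U=X\setminus\supp(D+\Delta)$. In this section we prove the following, and then verify its hypothesis in two cases.

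\begin{theorem}\label{t:exist}
Suppose that for every $k$ the image of $H_n(U;\FF)\to H_n(X;\FF)$ contains a $k$-essential class. Then \eqref{e:MA} is solvable for all $t>0$ outside a set of density zero.
\end{theorem}

Fix $\eta,k,\Sigma,T$ as in Section~\ref{s:MT}, and fix $t$ with
\begin{equation}\label{e:range}
k<u(t)<k+1-16n^2\eta .
\end{equation}
By Thom's theorem \cite{Th}, a $k$-essential class $\gamma$, or a nonzero multiple of it, is represented by a map $\iota:\Gamma\to U$ from a closed connected $\FF$-oriented $n$-manifold.

\subsection{Barycenters}

Give the space $\Prob(X)$ of probability measures its weak topology. It is compact and metrizable, and
\[
\calZ=\{\mu\in\Prob(X):(\supp\mu)^{k+1}\subset\Sigma\}
\]
is a closed subset. Let $B$ be the compact space of probability measures on $\Gamma$ whose support has at most $k$ points. Push-forward defines a map $\iota_*:B\to\calZ$.

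\begin{lemma}\label{l:link}
There is a neighborhood $\calN$ of $\calZ$ in $\Prob(X)$ in which $\iota_*$ is not null-homotopic.
\end{lemma}
\begin{proof}
We use \v Cech cohomology with coefficients in $\FF$. Let $\Theta$ be the open simplex $\{\theta\in\RR^k:\theta_i>0,\ \sum\theta_i=1\}$, and consider
\[
\widetilde\Omega=(X^k\setminus T)\times\Theta\longrightarrow\calZ,\qquad(x,\theta)\longmapsto\sum\theta_i\delta_{x_i}.
\]
If $\mu\in\calZ$ is close to $\sum\theta_i\delta_{x_i}$, its support contains points $x_i'$ close to $x_i$. Then $(x_i')\notin T$, so by the definition of $T$ the support contains no other point. Hence the image $\Omega$ is \emph{open} in $\calZ$, and $\widetilde\Omega\to\Omega$ is a covering with $k!$ sheets.

Since $\gamma$ is $k$-essential, there is $\xi\in H_c^{nk}(X^k\setminus T)$ whose image in $H^{nk}(X^k)$ is nonzero on $\gamma^{\times k}$. Put $q=nk+k-1$. Take the product of $\xi$ with a generator of $H_c^{k-1}(\Theta)$, transfer it to $H_c^q(\Omega)$, and extend by zero. This gives a class $\zeta\in\check H^q(\calZ)$.

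Let $B^\circ\subset B$ be the open set of measures with exactly $k$ atoms. It is a connected $q$-manifold, the quotient of $\mathrm{Conf}_k(\Gamma)\times\Theta$ by the symmetric group. It is $\FF$-orientable: for $\FF=\QQ$ the dimension $n$ is odd, so a transposition reverses the orientations of both $\Gamma^k$ and $\Theta$. The complement $B\setminus B^\circ$ has dimension at most $q-n-1\le q-2$. Thus $\check H^q(B)\cong H_c^q(B^\circ)\cong\FF$.

The preimage of $\Omega$ in $B$ is an open subset of $B^\circ$. The covering induced on it by $\widetilde\Omega$ is $(\Gamma^k\setminus(\iota^k)^{-1}T)\times\Theta$. Transfer commutes with proper pullback and with integration. Hence the pullback of $\zeta$ to $B$ corresponds to
\[
\pm\langle(\iota^k)^*\xi,[\Gamma^k]\rangle\ne0 .
\]
By the continuity of \v Cech cohomology, $\zeta$ extends to a closed neighborhood $\calN$ of $\calZ$. Then $\iota_*:B\to\calN$ is nonzero on $\check H^q$.
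\end{proof}

For $\epsilon>0$, let $\calM_\epsilon$ be the set of $\mu\in\Prob(X)$ such that
\[
\mu\le\epsilon\,e^{-t(\varphi-E(\varphi))}dV\qquad\text{for some }\varphi\in\calP .
\]

\begin{lemma}\label{l:conc}
For small $\epsilon$ we have $\calM_\epsilon\subset\calN$.
\end{lemma}
\begin{proof}
It suffices to show that a limit $\mu$ of measures $\mu_j\in\calM_{\epsilon_j}$, $\epsilon_j\to0$, lies in $\calZ$. If it does not, its support contains a tuple outside $\Sigma$. The open sets $B_i$ of Theorem~\ref{t:MT} then satisfy $\liminf\mu_j(B_i)\ge\mu(B_i)>0$ for all $i$. But the theorem gives $\min_i\mu_j(B_i)\le C\epsilon_j$.
\end{proof}

\subsection{Test functions}

For small $\rho>0$ put $\ell=\log\rho^{-2}$.

\begin{lemma}\label{l:energy}
Let $\chi$ be continuous with $-\lambda\le\chi\le0$, and suppose that it vanishes outside a union of $k$ balls of radius $\rho$. Then
\[
E(P(\chi))\ge-\frac{k\,(\lambda+C)^{n+1}}{(n+1)V(\ell-C)^n},
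\]
where $C$ depends only on $(X,\omega_0)$.
\end{lemma}
\begin{proof}
Put $v_s=P(\max(\chi,-s))$, so that $-s\le v_s\le0$, $v_0=0$ and $v_\lambda=P(\chi)$. Let $A$ be the union of the closed balls. The Bedford--Taylor capacity of a ball of radius $\rho$ in the concentric unit ball of $\CC^n$ is $\ell^{-n}$. Working in coordinate balls of a fixed size, we obtain
\[
\MA(v_s)(A)\le\frac{k(s+C)^n}{V(\ell-C)^n}.
\]
For $s<s'$, (a) gives $E(v_{s'})-E(v_s)\ge\int(v_{s'}-v_s)\MA(v_{s'})$. The integrand is at least $s-s'$ everywhere. By (d), outside $A$ the measure is carried by $\{v_{s'}=0\}$, where the integrand is nonnegative. Hence
\[
E(v_{s'})-E(v_s)\ge-(s'-s)\MA(v_{s'})(A).
\]
Sum over finer and finer subdivisions of $[0,\lambda]$.
\end{proof}

For $\beta\in B$, smooth the measure $\iota_*\beta$ by replacing each $\delta_x$ with the probability measure proportional to $(\rho-\mathrm{dist}(\cdot,x))_+dV$. We get a density $h_\beta\le Ce^{n\ell}$. It depends continuously on $\beta$ and is supported in $k$ balls of radius $\rho$. For small $\rho$, letting the radius decrease to $0$ gives a homotopy in $\calN$ from $\beta\mapsto h_\beta dV$ to $\iota_*$. Define
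\[
\lambda=(V/k)^{1/n}\ell,\qquad
\chi_\beta=-\frac1t\log\big(1+e^{t\lambda-n\ell}h_\beta\big),\qquad
\varphi_\beta=P(\chi_\beta).
\]
By (d), $H_0(\beta)=\varphi_\beta$ is a continuous map $B\to\calP$. Since $-\lambda-C\le\chi_\beta\le0$, Lemma~\ref{l:energy} gives $-E(\varphi_\beta)\le\lambda/(n+1)+O(1)$ as $\rho\to0$. Since $\varphi_\beta\le\chi_\beta$, we have $h_\beta\le e^{n\ell-t\lambda}e^{-t\varphi_\beta}$. Combining the two,
\begin{equation}\label{e:test}
h_\beta\le\epsilon_\rho\,e^{-t(\varphi_\beta-E(\varphi_\beta))},\qquad
\epsilon_\rho=C\exp\Big(-n\ell\big((u(t)/k)^{1/n}-1\big)\Big).
\end{equation}
By \eqref{e:range}, $\epsilon_\rho\to0$ as $\rho\to0$. The weight $f_t$ is bounded below by a positive constant near the compact set $\iota(\Gamma)\subset U$. Integrating \eqref{e:test} against $f_t\,dV$ therefore gives
\begin{equation}\label{e:low}
e^{t\calD_t(\varphi_\beta)}\le C\epsilon_\rho\qquad\text{for all }\beta\in B .
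\end{equation}
In particular $\calD_t$ is unbounded below.

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Take $\epsilon$ as in Lemma~\ref{l:conc}, and choose $\Lambda$ with $e^{-t\Lambda}\sup f_t\le\epsilon$. By \eqref{e:mu}, the continuous map $\varphi\mapsto\mu_\varphi$ sends $\{\calD_t<-\Lambda\}$ into $\calM_\epsilon\subset\calN$. For small $\rho$, \eqref{e:low} shows that $H_0$ takes values in this sublevel set, and $\epsilon_\rho\le\epsilon$.

Both $h_\beta dV$ and $\mu_{\varphi_\beta}$ are bounded by $\epsilon\,e^{-t(\varphi_\beta-E(\varphi_\beta))}dV$. So the segment between them lies in $\calM_\epsilon$, and $\beta\mapsto\mu_{\varphi_\beta}$ is homotopic to $\iota_*$ in $\calN$. By Lemma~\ref{l:link}, $H_0$ is not null-homotopic in $\{\calD_t<-\Lambda\}$.

By Proposition~\ref{p:minmax}, every point of the interval \eqref{e:range} is the right endpoint of an open interval on which \eqref{e:MA} is solvable almost everywhere. These intervals cover all but countably many points of \eqref{e:range}, and countably many of them have the same union. So \eqref{e:MA} is solvable almost everywhere in \eqref{e:range}.

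This holds for all $k$ outside a set of density zero. The values $u(t)$ for which there is no solution thus have upper density at most $16n^2\eta$. Since $\eta$ is arbitrary, they have density zero. The same is then true of the values $t=(n+1)(u/V)^{1/n}$, as one sees on dyadic intervals.
\end{proof}

\subsection{Holomorphic forms}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Let $T'$ be a proper Zariski closed subset of a connected projective manifold $Y$. The image of $H_*(T';\QQ)$ in $H_*(Y;\QQ)$ is the image of the homology of a resolution of $T'$ \cite[8.2.7]{De}. So a holomorphic form of top degree on $Y$ has zero period on every class coming from $T'$, and so does its conjugate.

Let $\alpha\ne0$ be a holomorphic $n$-form on $X$. Its class is nonzero on $U$. Otherwise its Poincar\'e dual would come from $X\setminus U$, and then $\int\alpha\wedge\bar\alpha=0$. So there is a rational class $\gamma$ coming from $U$ with $\int_\gamma\alpha\ne0$. The holomorphic top form $\mathrm{pr}_1^*\alpha\wedge\dots\wedge\mathrm{pr}_k^*\alpha$ on $X^k$ has period $\pm(\int_\gamma\alpha)^k\ne0$ on $\gamma^{\times k}$. Thus $\gamma$ is $k$-essential for every $k$. Apply Theorem~\ref{t:exist} with $\FF=\QQ$, and put $a=t+\kappa$.
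\end{proof}

\subsection{Very general hypersurfaces}

We use a degeneration argument in the spirit of Gabber's \cite{Ga}.

\begin{proof}[Proof of Theorem~\ref{t:B}]
Let $d\ge n+2$ be the degree of $X$. Then $K_X\equiv\kappa D$ with $\kappa\ge0$, and we take $\Delta=0$ and $\FF=\ZZ/2$. Let $\mathcal K(X)$ be the kernel of $H_n(X)\to H_n(\PP^{n+1})$. By the Lefschetz theorem, $H_{n-2}(D)\cong H_{n-2}(\PP^{n+1})$. So the Gysin map $H_n(X)\to H_{n-2}(D)$ vanishes on $\mathcal K(X)$, and every class in $\mathcal K(X)$ comes from $U$. It remains to show, for fixed $k$ and very general $X$, that $\mathcal K(X)$ contains a $k$-essential class.

The group $\mathcal K(X)$ is finite. If it contains no such class, there is a multihomogeneous form $Q$, not identically zero on $X^k$, such that
\begin{equation}\label{e:Q}
\gamma^{\times k}\text{ comes from }X^k\cap\{Q=0\}\text{ for every }\gamma\in\mathcal K(X).
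\end{equation}
Algebraic families are topologically locally trivial over the strata of a suitable stratification. So for a fixed multidegree, the pairs $(X,Q)$ satisfying \eqref{e:Q} form a constructible set. It suffices to show that its projection to the space of smooth hypersurfaces is not Zariski dense. Suppose that it is.

Choose a general form $F$ of degree $d$ with positive coefficients, put $G=(\sum x_i)^{d-n-2}$, and consider the pencil
\[
X_\epsilon=\{x_0x_1\cdots x_{n+1}G=\epsilon F\}.
\]
For small $\epsilon>0$, $X_\epsilon$ is smooth and satisfies \eqref{e:Q} for some $Q_\epsilon$. We can take the coefficients of $Q_\epsilon$ to be algebraic in $\epsilon$, and hence, after scaling, convergent power series in $\epsilon^{1/q}$ for some $q$.

The points of $X_\epsilon$ with positive real coordinates form a closed $n$-manifold. It bounds the region $\{x_0\cdots x_{n+1}G\ge\epsilon F\}$ of the open positive simplex in $\RR\PP^{n+1}$, so its class $\gamma$ lies in $\mathcal K(X_\epsilon)$. Near $[1:0:\dots:0]$, put $x_0=1$ and use the coordinates $z_1=x_1G/F$ and $z_i=x_i$ for $i\ge2$. There $X_\epsilon=\{z_1\cdots z_{n+1}=\epsilon\}$. If $w_i>0$ and $\sum w_i=1$, the torus
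\[
R_w=X_\epsilon\cap\{|z_i|=\epsilon^{w_i}\text{ for all }i\}
\]
meets the positive locus transversally in exactly one point. Hence every product $R=R_{w^1}\times\dots\times R_{w^k}$ has intersection number $1$ with $\gamma^{\times k}$.

Choose the $w^j$ so that $1$ and the numbers $w_i^j$, $i\le n$, are linearly independent over $\QQ$. Expand $Q_\epsilon$ as a power series in $\epsilon^{1/q}$ and the coordinates $z_i^j$ of the $k$ factors, and eliminate each $z^j_{n+1}$ using the equation of $X_\epsilon$. The resulting Laurent series is nonzero. On $R$, distinct Laurent monomials have absolute values equal to distinct powers of $\epsilon$. Only finitely many terms have exponent below any given bound, since all $w_i^j$ are positive. So one term dominates for small $\epsilon$, and $Q_\epsilon$ has no zero on $R$. This contradicts \eqref{e:Q}.
\end{proof}

\section{Further discussion}\label{s:disc}

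In dimension one the excluded parameters form a discrete set \cite{BDM}. We lose parameters in two places. Proposition~\ref{p:minmax} loses a null set, which could be recovered from a compactness theorem for solutions of \eqref{e:MA}. Theorem~\ref{t:sesh} loses the exceptional integers and the error $\eta$. If it holds for all large $k$ and all $\eta>0$, then our proof gives existence for almost every large $a$.

The parity assumption in Theorem~\ref{t:A} is used only to orient the barycenter space. In even dimensions one needs essential classes modulo $2$, and we do not know whether a holomorphic $n$-form always provides them. Fano manifolds are not covered. There it is natural to use forms with logarithmic poles along $D$, but this would require a version of Theorem~\ref{t:MT} that is uniform as the points approach $D$.

Finally, the family of test functions has dimension $(n+1)k-1$. This suggests that the solutions have Morse index about $(n+1)k$, so that the Laplacian has about that many eigenvalues below the Lichnerowicz threshold. It would be interesting to prove this, and to relate the degenerate solutions to meromorphic vector fields, as is done for reducible metrics on Riemann surfaces in \cite{XZ}.

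\end{document}
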